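\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Uch}{Uch}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\DL}{DL}
\DeclareMathOperator{\Corr}{Corr}\DeclareMathOperator{\str}{str}
\newcommand{\G}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bE}{\mathbf E}
\newcommand{\bT}{\mathbf T}\newcommand{\bB}{\mathbf B}\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}\newcommand{\bU}{\mathbf U}
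\newcommand{\E}{\mathcal E}\newcommand{\F}{\mathbb F}\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}\newcommand{\cJ}{\mathcal J}
\newcommand{\Br}{\mathfrak B}\newcommand{\one}{\mathbf 1}\newcommand{\bw}{\mathbf w}
\newcommand{\sR}{\mathsf R}\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf y}
\newcommand{\IC}{\mathrm{IC}}\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\setlist[enumerate]{leftmargin=*,itemsep=3pt}
\numberwithin{equation}{section}
\title{Uniqueness of the pinned Jordan decomposition\\ for finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Let $\G$ be a connected reductive group over a finite field, with no condition
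on the characteristic or on the centre. Centralizers in an extended braid group
act projectively on the cohomology of the Deligne--Lusztig varieties of $\G$.
We prove that the traces of these operators span all class functions on $\G^F$.
A rational pinning normalizes the traces, and exactly one bijection from a
rational Lusztig series to the unipotent characters of the full dual centralizer
preserves them. This bijection commutes with Harish--Chandra induction and with
pinned automorphisms. For connected centre it is the Jordan decomposition of
Digne and Michel. Their uniqueness theorem thus extends to every connected
reductive group, with one family of identities in place of seven axioms.
\end{abstract}
\begingroup\small\tableofcontents\endgroup

\section{Introduction}

Fix a connected reductive group $\G$ over $\F_q$, with Frobenius $F$ and dual
$(\G^*,F^*)$. Italic letters denote groups of rational points. Let $s\in G^*$ be
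semisimple and let $\bH=C_{\G^*}(s)$. Lusztig's Jordan decomposition
\cite{L84,L88} is a bijection from the rational series $\E(G,s)$ onto the set
$\Uch(H)$ of irreducible characters of $H$ lying over unipotent characters of
$H^\circ$. Up to sign it preserves scalar products with Deligne--Lusztig
characters. This property does not determine the bijection. For instance, it
cannot distinguish two characters in one diagonal orbit.

Digne and Michel showed that seven axioms single out one Jordan decomposition
for groups with connected centre \cite[Theorem~7.1]{DM90}. Schaeffer Fry, Taylor
and Vinroot extended this to series with $H=H^\circ$ \cite{SFTV}. For arbitrary
centre and characteristic $p\geq5$, Arote and Mishra construct bijections that
commute with Harish--Chandra induction \cite[Theorem~1.1]{AM}. These depend on a
pinning and on an auxiliary global normalization, and their stated properties do
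not determine them: in $\mathrm{SL}_2(q)$ one may exchange the images of the two
characters of degree $(q-1)/2$. Lusztig and Yun \cite{LY}, Solleveld \cite{So}
and Eteve \cite{Et} give geometric constructions that depend only on a pinning.
These hold in every characteristic, with an endoscopic group in place of $H$.
Eteve also proves compatibility with Lusztig induction, isogenies and
automorphisms. To our knowledge, no property has been shown to
\emph{characterize} a Jordan decomposition for general $\G$ when $H\ne H^\circ$.
We obtain one by enlarging the family of Deligne--Lusztig characters.

Let $W^\circ$ be the Weyl group of $\bH^\circ$, let $\Br$ be its braid group, and
put $A=H/H^\circ$. The Frobenius gives a diagram automorphism $\sigma$ of
$W^\circ$. The Deligne--Lusztig characters of the series are the Euler
characteristics of graded $G$-modules $H_c^*(X_w,\cL_w)$, for $w\in W^\circ$. Let
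$\bw\in\Br$ be the positive lift of $w$, and let $C(w)$ be the centralizer of
$\bw\sigma$ in $\Br\rtimes A$. Each $c\in C(w)$ defines an automorphism $D_c$ of
this module, up to a scalar (Definition~\ref{def:trace}). Let $\Xi_\cP$ be the
Alvis--Curtis dual of the Gelfand--Graev character of a rational pinning $\cP$.
We put
\[
 R^G_{w,c}(g)=\sum_i(-1)^i\operatorname{Tr}\bigl(gD_c\mid H_c^i(X_w,\cL_w)\bigr),
 \qquad\text{with $D_c$ scaled so that }\ip{R^G_{w,c}}{\Xi_\cP}=1.
\]
We shall see that this scaling is possible. For $c=1$ one recovers the
Deligne--Lusztig characters. The same construction gives class functions
$R^H_{w,c}$ on $H$, scaled so that $\ip{R^H_{w,c}}{1_H}=1$. (Duality replaces
$\sigma$ by $\sigma^{-1}$; Section~\ref{sec:dual} gives the resulting
relabelling.) As usual $\epsilon_{\mathbf X}$ denotes $-1$ to the power of the
$\F_q$-rank of $\mathbf X$.

\begin{theorem}[Completeness of the braid traces]\label{thm:complete}
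The functions $R^G_{w,c}$, for $w\in W^\circ$ and $c\in C(w)$, span the same space
as $\E(G,s)$. As $s$ varies they span all class functions on $G$.
\end{theorem}

\begin{theorem}[The unique pinned Jordan decomposition]\label{thm:main}
Let $\G$ be a connected reductive group over an arbitrary finite field, with a
rational pinning $\cP$, and let $s\in G^*$ be semisimple. There is exactly one
bijection $J=J^G_{s,\cP}\colon\E(G,s)\to\Uch(H)$ such that
\begin{equation}\label{eq:main}
 \ip{R^G_{w,c}}{\rho}_G=\epsilon_\G\epsilon_{\bH^\circ}\ip{R^H_{w,c}}{J(\rho)}_H
 \qquad\bigl(\rho\in\E(G,s),\ w\in W^\circ,\ c\in C(w)\bigr).
\end{equation}
Its linear extension has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item It satisfies the Deligne--Lusztig scalar-product formula, which is the case
$c=1$, and $\rho(1)=|G|_{p'}|H|_{p'}^{-1}J(\rho)(1)$. It sends the semisimple
character selected by $\cP$ to $1_H$.
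\item Let $\bL$ be a standard Levi subgroup of an $F$-stable parabolic $\bP$, with
$s\in L^*$. Put $\bH_L=C_{\bL^*}(s)$ and $\bP_H=C_{\bP^*}(s)$, and let $\cP_L$ be
the restricted pinning. Then
\[
 J^G_{s,\cP}\circ R^G_{L\subset P}=R^H_{H_L\subset P_H}\circ J^L_{s,\cP_L}.
\]
\item Let $f\colon\G\to\G'$ be a bijective morphism that commutes with Frobenius
and carries $\Xi_\cP$ to $\Xi_{\cP'}$. If $f^*$ is a dual morphism and
$s=f^*(s')$, then $J^{G'}_{s',\cP'}(\rho\circ f^{-1})=J^G_{s,\cP}(\rho)\circ f^*$.
\item Let $\G\subset\widetilde\G$ be a regular embedding and $\tilde s$ a rational
lift of $s$. For $\tilde\rho\in\E(\widetilde G,\tilde s)$ and $g\in\widetilde G$,
\[
 J^G_{s,\cP}(\tilde\rho|_G)=\Ind_{H^\circ}^HJ^{\widetilde G}_{\tilde s,\cP}(\tilde\rho),
 \qquad J^G_{s,\Ad(g)\cP}(\rho)=J^G_{s,\cP}(\rho)\otimes\chi_g^{-1}.
\]
Here $\chi_g(h)$ is the value at $g$ of the linear character dual to the central
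element $\tilde h\tilde s\tilde h^{-1}\tilde s^{-1}$, where $\tilde h$ lifts $h$.
\item If $Z(\G)$ is connected, $J$ is the Jordan decomposition of Digne and Michel.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:main} involves a single pair $(\G,s)$. In the example from
$\mathrm{SL}_2(q)$ one has $W^\circ=1$ and $A=\{1,a\}$, and $D_a$ is a multiple of
the inverse Frobenius of the Drinfeld curve. The two traces are $-\rho_+-\rho_-$
and $-\rho_++\rho_-$, where $\rho_+$ is the character that is generic for $\cP$.

The character $\chi_g$ is the inverse of the one in \cite{AM}. Following $J$ by
complex conjugation gives that convention and preserves (1)--(3). So the theorem
of Arote and Mishra holds in every characteristic, and \eqref{eq:main} replaces
its global normalization. Relative to \cite{LY,So,Et}, the main new assertions are
Theorem~\ref{thm:complete}, the characterization \eqref{eq:main}, and (5). We work
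with one fixed prime $\ell\ne p$ and do not study independence of $\ell$.

\paragraph{Separating characters by braid operators.}
Operators from braid centralizers were introduced by Brou\'e and Michel \cite{BM}
and studied in \cite{DM06,DMR}. They include Frobenius and the generators of
Iwahori--Hecke algebras, which are the two invariants in the second axiom of
\cite{DM90}. By a theorem of Lusztig \cite{L02}, a cuspidal unipotent character
occurs once in the cohomology of a suitable Deligne--Lusztig variety. This fact
is used in \cite{AM} to choose extensions of cuspidal characters. We show that,
after Harish--Chandra induction, the braid operators on such a variety span the
endomorphism algebra of the whole series. Completeness follows by triangularity.

\paragraph{Matching the operators.}
For existence we follow the strategy of \cite{LY,Et}. The representations of $G$
are recovered from a Hecke category, and this category is compared with that of
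$H$ through Soergel bimodules. We carry out the construction in full because the
operators $D_c$ must be followed through it. Only the neutral-block equivalence of
\cite{LY} is needed.

\paragraph{Organization of the proof.}
Part~\ref{part:traces} defines the traces, computes the intertwining operators
between intersection cohomology modules (Theorem~\ref{thm:hom}), and proves
completeness for unipotent characters (Theorem~\ref{thm:unip}).
Part~\ref{part:JD} matches the traces of $G$ with those of $H$.
Theorems~\ref{thm:complete} and~\ref{thm:main} are deduced in
Section~\ref{sec:end}.

\part{Traces of braid operators}\label{part:traces}
\section{Notation and conventions}\label{sec:notation}

Coefficients are in $\overline{\mathbb Q}_\ell\cong\mathbb C$. We fix a nontrivial
character of $\F_p$ and the usual identifications of roots of unity. Tate twists
are trivialized except when weights are discussed. The sign $\doteq$ means
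equality up to a nonzero scalar, and $\str$ denotes an alternating trace.

Let $\bT\subset\bB$ be the Borel pair of $\cP$, with Weyl group $W$, character
lattice $X$ and cocharacter lattice $Y$. Choose a Borel pair $\bT^*\subset\bB^*$
of $\G^*$ with $s\in\bT^*$, such that $\bT^*$ and $\bB^*\cap\bH^\circ$ are
$F^*$-stable. It identifies $\bT^*$ with the dual of $\bT$. Then $s$ becomes a
Kummer local system $\cL$ on $\bT$, and $F^*$ becomes the transpose of $zF$ for
some $z\in W$. The map $zF$ fixes $\cL$ and acts on $Y$ as $q\sigma$, with
$\sigma$ of finite order. The stabilizer of $\cL$ in $W$ is
$W^\circ\rtimes\Omega$, where $\Omega$ and $\sigma$ preserve the set $S$ of simple
reflections of $W^\circ$. The group $A\cong\Omega^\sigma$ is abelian of order
prime to $p$.

For $w\in W^\circ$, let $X_w$ be the Deligne--Lusztig variety of $\G$ for $wz$, and
let $\cL_w$ be the local system on it defined by $\cL$. The Euler characteristic
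$R_w$ of $H^*_c(X_w,\cL_w)$ is a Deligne--Lusztig character for a torus $\bT_w$ of
type $wz$. The constituents of the $R_w$ form $\E(G,s)$.

We use three standard properties of $\Xi_\cP$ \cite[\S10]{DL}, \cite[\S\S2--3]{DLM}.
Its scalar product with each Deligne--Lusztig character is $1$. It has exactly one
constituent in $\E(G,s)$, the semisimple character $\rho_{s,\cP}$. Its
Harish--Chandra restriction to a standard Levi $L$ is $\Xi_{\cP_L}$.

Let $\bE$ be the algebraic group $\bH^\circ$, with an $F^*$-stable pinning. Let
$\sigma$ and $A$ act on it by pinned automorphisms, and let $F_q$ be its split
Frobenius. Because of the transposition, $F^*=\sigma^{-1}F_q$ on $\bE$. The form
that is compared directly with $\G$ is the \emph{opposite form}
\[
 E=\bE^{\sigma F_q},\qquad \widehat\bE=\bE\rtimes A,\qquad\widehat E=E\rtimes A .
\]
Pull-back along each of the maps
\begin{equation}\label{eq:adjoint}
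 \widehat E\to\bE_{\rm ad}^{\sigma F_q}\rtimes A,\qquad
 H\to(\bH/Z(\bH^\circ))^{F^*}=\bE_{\rm ad}^{\sigma^{-1}F_q}\rtimes A
\end{equation}
is a bijection on unipotent characters, by \cite[7.10]{DL} and Clifford theory.
For $a\in A$, a \emph{unipotent class function} on $Ea$ is a linear combination of
the restrictions to $Ea$ of extensions of $a$-stable members of $\Uch(E)$.

\section{Braid operators on Deligne--Lusztig cohomology}\label{sec:operators}

This section and the next apply to $(\G,F,\cL,z)$ and also to
$(\widehat\bE,\sigma F_q,1,1)$. In the second case the Weyl group is
$W^\circ\rtimes A$, we take $\Omega=A$, and the integer $n$ below is $1$.

\subsection{The monodromic Hecke category}
Choose $n$ prime to $p$ with $\cL^{\otimes n}$ trivial. Let
$\widetilde\bB\to\bB$ be the pull-back of the $n$th power map of $\bT$. The stack
$\cB=[\G/\widetilde\bB]$ is a finite gerbe over the flag variety. It is smooth and
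proper, of dimension $d$ say. The category $\cD=D^b_\G(\cB\times\cB)$ is the sum of
the monodromic Hecke categories of \cite{LY} whose left and right monodromies have
order dividing $n$.

We write $K(\sx,\sy)$ for the pull-back of $K$ along the indicated coordinates.
The convolution $K*M$ is the direct image of $K(\sx,\sy)\otimes M(\sy,\sx')$ on the
coordinates $(\sx,\sx')$. The unit, or its summand of a given monodromy, is
denoted by $\one$. Each $M$ has the two-sided dual
$M^\vee(\sy,\sx)=\mathbb DM(\sx,\sy)[-2d]$. The evaluation
$\ev\colon M^\vee*M\to\one$ restricts to the diagonal, pairs $M$ with $\mathbb DM$,
and integrates over the middle variable. Direct image by Frobenius is a monoidal
autoequivalence, written $F$. Put $\sR=H^*_\bT(\mathrm{pt})$.

For $x\in W$, the orbit $O_x\subset\cB^2$ carries one equivariant rank-one local
system for each left monodromy. Its extension by zero, direct image and
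intermediate extension are $\Delta_x$, $\nabla_x$ and $\IC_x$. All three are placed
in degree zero on $O_x$, and the monodromy is read from the context. Let $\cS$
consist of the sums of even shifts of the $\IC_x$. A complex is \emph{$*$-even} if
it is an iterated extension of even shifts of the $\Delta_x$, and \emph{$!$-even}
if the same holds with the $\nabla_x$. Let $\cD^\circ$ be generated by the
$\Delta_w$ with $w\in W^\circ$ and monodromy $\cL$, and put
$\cS^\circ=\cS\cap\cD^\circ$. We need the following results of Lusztig and Yun
\cite[\S\S3--5, \S\S7--8, Theorem~9.2]{LY}, stated in this normalization.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item Each $\Delta_x$ is invertible, with inverse an even shift of
$\nabla_{x^{-1}}$. The objects of $\cS$ are $*$-even and $!$-even, and $\cS$ is
stable under convolution and duals. Convolution with an object of $\cS$ preserves
both kinds of evenness.
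\item Objects of left monodromy $\cL$ decompose into mutually orthogonal blocks
indexed by the cosets $W^\circ x$, compatibly with convolution. If $x$ is the
shortest element of its coset, then $\Delta_x=\IC_x=\nabla_x$; call this object
$\xi_x$. Convolution with $\xi_x$ permutes the objects $\Delta$, and the objects
$\IC$, up to even shifts. This applies to $x=z$ and to $x\in\Omega$.
\item The graded monoidal category $\cS^\circ$ is equivalent to the category
$\SBim$ of evenly graded Soergel bimodules for $W^\circ$ acting on $\sR$. The
equivalence is the identity on $\End^\bullet(\one)=\sR$.
\item For $r\in S$ let $B_r\to\one$ correspond to the multiplication
$\sR\otimes_{\sR^r}\sR\to\sR$, and let $\Delta(\mathbf r)$ be its fibre. These
objects satisfy the braid relations, so words define objects $\Delta(\beta)$ for
$\beta\in\Br$. The object $\Delta(\bw)$ is an even shift of $\Delta_w$. The braid
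relations hold for mixed complexes over a sufficiently large finite field. Between
objects of $\cS^\circ$ of weight zero, $\Hom^i$ is pure of weight $i$.
\end{enumerate}

\subsection{The operators}
For $K\in\cD$ consider the graded $G$-module
\[
 \DL(K)=H^*\bigl(\cB,K(\sx,F\sx)\bigr).
\]
Then $\DL(\Delta_{wz})=H_c^*(X_w,\cL_w)$. There is an isomorphism
\[
 \cyc\colon\DL(K*FN)\xrightarrow{\ \sim\ }\DL(N*K).
\]
Indeed, both sides are the cohomology of $N(\sy,\sx)\otimes K(\sx,F\sy)$ on
$\cB^2$; on the left one substitutes $F\sy$ for the middle variable. It is natural
in $K$ and $N$. Moving $N_1*N_2$ to the front is the same as moving $N_2$ and then
$N_1$. For $K=\one$ it is pull-back by Frobenius.

Given $K$ and $K'$, put $Q(M,N)=\Hom^\bullet(K,M*K'*FN)$. For
$\phi\in Q(M,M^\vee)$ define
\[
 \Theta_M(\phi)\colon\DL(K)\xrightarrow{\phi}\DL(M*K'*FM^\vee)
 \xrightarrow{\cyc}\DL(M^\vee*M*K')\xrightarrow{\ev}\DL(K').
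\]
The properties of $\cyc$ give
\begin{align}
 \Theta_M\bigl((f*1*1)\psi\bigr)&=\Theta_{M'}\bigl((1*1*Ff^\vee)\psi\bigr),
 \label{eq:dinat}\\
 \Theta_{M'}(\phi')\circ\Theta_M(\phi)&=\Theta_{M*M'}\bigl((1*\phi'*1)\phi\bigr).
 \label{eq:comp}
\end{align}
In the first line $f\colon M'\to M$ has even degree and $\psi\in Q(M',M^\vee)$.
By \eqref{eq:comp}, $\Theta_M(\phi)$ is invertible if $M$ and $\phi$ are. The
triangle identities for duals show that $\cyc$ is itself of the form $\Theta$. They
also show that for $M=K$, $K'=FK$ and $\phi$ the coevaluation,
\begin{equation}\label{eq:frob}
 \Theta_K(\phi)\colon\DL(K)\to\DL(FK)\quad\text{is the inverse of pull-back by Frobenius.}
\end{equation}

These operators are cohomological correspondences. For a closed union of orbits
$Z\subset\cB^2$, or for a single orbit $Z$, with projections $p_1,p_2$ to $\cB$, put
\[
 \Corr_Z=\Hom^\bullet_G\bigl(p_1^*K(\sx,F\sx),\,p_2^!K'(\sy,F\sy)\bigr).
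\]
Thus $\Corr_{\cB^2}=\Hom_G(\DL K,\DL K')$. By adjunction $\phi$ is a morphism
\begin{equation}\label{eq:kernel}
 K(\sx,\sx')\longrightarrow M(\sx,\sy)\otimes K'(\sy,\sy')\otimes(FM^\vee)(\sy',\sx')
\end{equation}
on $\cB^4$. Pull it back along $\sx'=F\sx$, $\sy'=F\sy$, and pair $M$ with
$M^\vee$. If $M$ is supported on the closed set $Z$, the result is an element
$\theta_M(\phi)\in\Corr_Z$. It satisfies \eqref{eq:dinat}. By the descriptions of
$\cyc$ and $\ev$, its image in $\Corr_{\cB^2}$ is $\Theta_M(\phi)$.

Put $\Phi(M)=\xi_z*FM*\xi_z^{-1}$. This functor carries $B_r\to\one$ to
$B_{\sigma(r)}\to\one$, and $\Phi(\xi_a)\cong\xi_a$ for $a\in A$. Conjugation by
$\xi_a$ carries $B_r\to\one$ to $B_{a(r)}\to\one$. For
$c=\beta a\in\Br\rtimes A$ put $\Delta(c)=\Delta(\beta)*\xi_a$. Put also
$K_w=\Delta(\bw)*\xi_z$, which is an even shift of $\Delta_{wz}$. If $c\in C(w)$,
then by (H4) there is an isomorphism
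\[
 \phi\colon K_w\xrightarrow{\ \sim\ }\Delta(c)*K_w*F\Delta(c)^\vee .
\]
It is unique up to a scalar because $K_w$ is invertible.

\begin{definition}[Braid traces]\label{def:trace}
Put $D_c=\Theta_{\Delta(c)}(\phi)$ and
$R^G_{w,c}(g)=\str(gD_c\mid H_c^*(X_w,\cL_w))$. The corresponding function on
$\widehat E$ is denoted by $R^E_{w,c}$. Until Theorem~\ref{thm:match} both are
defined only up to a nonzero scalar, except that we take $D_1=1$.
\end{definition}

By \eqref{eq:comp}, $D_{cc'}\doteq D_{c'}D_c$. The functions do not depend on the
Borel pair chosen in Section~\ref{sec:notation}. Indeed, up to conjugation by
$H^\circ$, another choice conjugates $(\cL,zF)$ by the shortest element $x$ of a
coset $W^\circ x$. It replaces $K_w$ by $\xi_x^{-1}*K_w*F\xi_x$ and conjugates
$\Delta(c)$ by $\xi_x$, up to even shifts. By \eqref{eq:comp}, an operator
$\Theta_{\xi_x}$ intertwines the two versions of $D_c$ up to a scalar.

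\begin{lemma}[Induction from a Levi subgroup]\label{lem:levi}
Let $\bL\bU$ be a standard parabolic subgroup, and let $\nu\in W$ be such that
$F'=\Ad(\dot\nu)F$ stabilizes $\bL$ and $\bB\cap\bL$. Put $L=\bL^{F'}$ and
$Y_\nu=\{g\bU\mid g^{-1}F(g)\in\bU\dot\nu F(\bU)\}$. For $K$ in the Hecke category
$\cD_L\subset\cD$ of $\bL$, we have
\[
 \DL(K*\Delta_\nu)=H_c^*(Y_\nu)\otimes_L\DL_{\bL,F'}(K),
\]
compatibly with the operators $\Theta_M$ for $M\in\cD_L$. Suppose that $(\cL,z_L)$
represents $s$ for $(\bL,F')$, and write $z_L\nu=\nu^\circ z$ with
$\nu^\circ\in W^\circ$. Then
\[
 R_\bL^\G(R^L_{w,c})\doteq R^G_{w\nu^\circ,c}.
\]
For $\nu=1$ the same holds for subgroups $\bL\rtimes A'$ of $\widehat\bE$, where
$A'\subset A$ normalizes $\bL$.
\end{lemma}
\begin{proof}
The complex $K*\Delta_\nu$ is the extension by zero of the pull-back of $K$ along
$\bU\bL\dot\nu F(\bU)\to\bL$. The same description gives
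$\Delta_\nu*FN\cong F'N*\Delta_\nu$ for $N\in\cD_L$. The locus where $(\sx,F\sx)$
lies in this double coset is $Y_\nu\times^L\cB_L$, and the K\"unneth formula gives
the first assertion. The isomorphism $\cyc$ for $N\in\cD_L$ is computed on
$Y_\nu\times^L\cB_L^2$. There the sheaf is pulled back from
$N(\sy,\sx)\otimes K(\sx,F'\sy)$, so $\cyc$ is induced by that of $(\bL,F')$. This
proves compatibility with $\Theta_M$. Finally
$\Delta_{wz_L}*\Delta_\nu\cong\Delta_{w\nu^\circ z}$.
\end{proof}

\section{Intertwining operators and parity}\label{sec:hom}

Theorem~\ref{thm:hom} below is a form, for pure complexes, of the description of
representations of $G$ by a categorical centre or trace \cite{L15,Et,GRV}. We give
a direct proof. In the case of $\widehat\bE$, the complexes $K$ and $K'$ are assumed
to lie in $\cD^\circ$.

Let $O$ be an orbit and $m$ an equivariant rank-one local system on it, with
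extensions $\Delta_m$, $\nabla_m$, $\IC_m$. Then $\Delta_m^\vee$ is an even shift of
an object $\nabla$. Put $Q_m=Q(\nabla_m,\Delta_m^\vee)$. This is a module over
$H^*_\G(O)\otimes H^*_\G(FO)\cong\sR\otimes\sR$. Let $\mathfrak a$ be the ideal
generated by the classes $F^*\lambda\otimes1-1\otimes\lambda$ with
$\lambda\in H^2_\G(FO)$. Call an $\sR\otimes\sR$-module \emph{standard} if it is a
shift of $\sR$ on which the two actions differ by an element of the Weyl group.

\begin{lemma}[Correspondences on one orbit]\label{lem:orbit}
Suppose that each $Q_m$ has a finite filtration with standard quotients. Then
$\Corr_O=\bigoplus_mQ_m/\mathfrak aQ_m$. If $O$ is open in the support of $M$ and
$M|_O=m$, then $\theta_M(\phi)|_O$ is the class of the image of $\phi$ under
$Q(M,M^\vee)\to Q_m$.
\end{lemma}
\begin{proof}
Put $\mathcal Y=[\G\backslash(O\times FO)]$, with coordinates
$(\sx,\sy,\sx',\sy')$. By adjunction and the K\"unneth formula, up to an even shift,
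\[
 Q_m=\Hom^\bullet_{\mathcal Y}\bigl(K(\sx,\sx'),\,(m\boxtimes Fm^{-1})\otimes K'(\sy,\sy')\bigr).
\]
Let $\pi\colon[G\backslash O]\to\mathcal Y$ be the graph of Frobenius. Up to the
same shift, $\Corr_O=\Hom^\bullet(\pi^*K,\pi^*K')$. By \eqref{eq:kernel},
$\theta_M(\phi)|_O$ is the pull-back under $\pi$ of the image of $\phi$ in $Q_m$.

By Lang's theorem, $\pi$ is the base change of
\[
 (1,F)\colon[\G\backslash O]\longrightarrow[\G\backslash O]\times[\G\backslash FO].
\]
(For $\widehat\bE$ this holds where $\sx$ and $\sx'$ lie in the same component. That
locus is open and closed and contains the support of $K$.) The stack
$[\G\backslash O]$ classifies an extension of $\bT\times\bT[n]$ by a connected
unipotent group. Hence $\pi$ is an affine space bundle over a
$(\bT\times\bT[n])$-torsor on $\mathcal Y$. The finite part of the torsor
contributes the sum of the local systems $m\boxtimes Fm^{-1}$. The Chern classes of
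the toral part are the generators of $\mathfrak a$. On a standard module they act
as multiplication by $(q\varphi-1)\lambda$, where $\varphi$ is an automorphism of
finite order of $H^2_\bT(\mathrm{pt})$. Since $q\varphi-1$ is invertible, a basis of
these classes is a regular sequence on each standard module, and therefore on
$Q_m$. The Gysin sequences now give the result.
\end{proof}

\begin{theorem}[Intertwining operators]\label{thm:hom}
For $K,K'\in\cS$, the maps $\Theta_M$ identify $\Hom_G(\DL K,\DL K')$ with the
quotient of $\bigoplus_{M\in\cS}Q(M,M^\vee)$ by the relations \eqref{eq:dinat}.
\end{theorem}
\begin{proof}
We start with two consequences of parity, as in \cite[\S2]{JMW}. The graded $\Hom$
from a $*$-even complex to a $!$-even complex is even and has a filtration with
standard quotients. Restriction of such morphisms to an open orbit of the support
is surjective. By (H1) this applies to
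\[
 Q(\nabla_x,\nabla_{x'})=\Hom^\bullet(\nabla_x^{-1}*K,\,K'*F\nabla_{x'}).
\]
So Lemma~\ref{lem:orbit} applies. Moreover, on $!$-even complexes $Q$ takes
triangles in either variable to short exact sequences.

Secondly, let $N$ be $!$-even and supported on a closed set $Z'$. Then any morphism
from $K_0\in\cS$ to $N$ factors through an object of $\cS$ supported on $Z'$. To see
this, take an open orbit $O'$ of $Z'$, and choose $M'\in\cS$ supported on $Z'$ with
$M'|_{O'}\cong N|_{O'}$. Lift this isomorphism to $M'\to N$, and lift the
restriction of the given morphism to $K_0\to M'$. The composite differs from the
given morphism by one that vanishes on $O'$. The difference factors through the
$!$-restriction of $N$ to $Z'\setminus O'$, and we conclude by induction.

For closed $Z$, let $\cT_Z$ be the quotient in the statement, formed with objects
supported on $Z$ only. We prove by induction that $\theta\colon\cT_Z\to\Corr_Z$ is
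bijective. Let $O$ be an open orbit of $Z$, with complement $Z'$. For $M=\IC_m$
there are triangles
\[
 M_1\to M\to\nabla_m,\qquad N_1\to M^\vee\to\Delta_m^\vee,
\]
with $M_1$ and $N_1^\vee$ supported on $Z'$, and with $M_1$ and $N_1$ both $!$-even.
Hence $Q(M,M^\vee)\to Q_m$ is surjective, with kernel $Q(M_1,M^\vee)+Q(M,N_1)$. By
Lemma~\ref{lem:orbit}, $\cT_Z\to\Corr_O$ is surjective. The localization sequence
is therefore short exact:
\[
 0\to\Corr_{Z'}\to\Corr_Z\to\Corr_O\to0 .
\]
It remains to show that the kernel of $\cT_Z\to\Corr_O$ comes from $\cT_{Z'}$.

Modulo the image of $\cT_{Z'}$, an element of this kernel is a sum of classes
$\phi_m\in Q(\IC_m,\IC_m^\vee)$ whose images lie in $\mathfrak aQ_m$. The relations
\eqref{eq:dinat} with $f$ given by an element of $\sR$ map onto $\mathfrak aQ_m$. We
may thus assume that $\phi_m$ lies in $Q(M_1,M^\vee)+Q(M,N_1)$. By duality, an
element of $Q(M_1,M^\vee)$ is a morphism from an object of $\cS$ to $M_1$. It factors
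through some $M'\in\cS$ supported on $Z'$, and \eqref{eq:dinat} moves it into
$Q(M',M'^\vee)$. The same argument in the second variable treats $Q(M,N_1)$.
\end{proof}

\begin{corollary}[Parity]\label{cor:parity}
An irreducible representation occurs in the modules $\DL(K)$, $K\in\cS$, in degrees
of one parity only. In particular there is no cancellation in their Euler
characteristics.
\end{corollary}
\begin{proof}
The spaces $Q(M,M^\vee)$ are even, so there are no intertwiners of odd degree.
\end{proof}

\section{Completeness for unipotent characters}\label{sec:unip}

Here $X(w)$ denotes the Deligne--Lusztig variety of $(\bE,F)$, with $F=\sigma F_q$.
For a $\sigma$-stable $I\subset S$, let $\bL_I$ be the standard Levi, with Weyl group
$W_I$ and braid group $\Br_I$. Let $W(I)$ be the group of $\sigma$-fixed elements of
$W^\circ$ that permute the simple roots of $I$. If $u$ is a cuspidal unipotent
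character of $L_I$, call $w\in W_I$ \emph{minimal for $u$} if it has least length
among the elements whose Deligne--Lusztig character for $L_I$ contains $u$. We use
the following facts.
\begin{enumerate}[label=\textup{(U\arabic*)}]
\item The minimal elements for $u$ lie in one $\sigma$-conjugacy class of $W_I$, and
$u$ has multiplicity $\pm1$ in their Deligne--Lusztig character \cite[\S2]{L02}.
\item Two distinct cuspidal unipotent characters of an $F$-simple group that have a
common minimal element have different eigenvalues of $F^\delta$. Here $\delta$ is
the order of $\sigma$ on the diagram of that group.
\item Each unipotent Harish--Chandra series of $E$ comes from exactly one pair
$(I,u)$, and $W(I)$ fixes $u$ \cite[3.25]{L78}.
\item If $w,w'$ have minimal length in one $\sigma$-conjugacy class of $W_I$, then
$\bw\sigma$ and $\bw'\sigma$ are conjugate under $\Br_I$ \cite{HN}.
\end{enumerate}
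Statement (U1) passes from simple groups to products and restrictions of scalars.
For the nonsplit simple groups the class is as follows. In ${}^2A_{k(k+1)/2-1}$ the
permutation $ww_0$ has cycle type $(2k-1,2k-5,\ldots)$. In ${}^2D_{k^2}$ the element
$w\sigma$ has negative cycles of lengths $2k-1,2k-3,\ldots,1$. For ${}^3D_4[1]$ and
${}^2E_6[1]$ it is the $6$-regular class, and in the other cases it is the Coxeter
class. As for (U2), the eigenvalues distinguish the cuspidal unipotent characters of
a simple group, except for the two with eigenvalue $1$ in $F_4$ and in $E_8$
\cite{L78,L84}. Their minimal elements have characteristic polynomials
$\Phi_6^2$ and $\Phi_4^2$, respectively $\Phi_{12}^2$ and $\Phi_6^4$ \cite[\S2]{L02}.

\begin{proposition}[Generation of the endomorphism algebra]\label{prop:generate}
Let $w\in W_I$, and let $\mathcal U$ be the set of cuspidal unipotent characters of
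$L=L_I$ for which $w$ is minimal. Then
$V=\bigoplus_{u\in\mathcal U}R_L^E(u)$ is a sum of isotypic components of
$H_c^*(X(w))$. The operators $D_c$ with $c\in C(w)\cap\Br$ span $\End_E(V)$.
\end{proposition}
\begin{proof}
Suppose that a character $u$ of $L$ lies in no Deligne--Lusztig character indexed by
an element shorter than $w$. By Corollary~\ref{cor:parity}, it does not occur in
$\DL_\bL(\IC_x)$ for $x<w$. These $\IC_x$ generate the cone of $\Delta_w\to\IC_w$.
Applying the corollary to $\IC_w$ gives
\begin{equation}\label{eq:minimal}
 \dim\Hom_L\bigl(u,H_c^*(X_L(w))\bigr)=\bigl|\ip{R^\bL_w}{u}\bigr|,
\end{equation}
where $R_w^\bL$ is the Euler characteristic of the variety $X_L(w)$ of $\bL$. For
$u\in\mathcal U$ this dimension is $1$. Now $H_c^*(X(w))$ is Harish--Chandra induced
from $H_c^*(X_L(w))$, so (U3) gives the first assertion. It also gives
$\End_E(V)=\prod_u\End_E(R_L^Eu)$, where each factor has dimension $|W(I)|$.

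The span of the $D_c$ is an algebra. Let $w_1$ be the component of $w$ in an
$F$-simple factor of $\bL$, on whose diagram $\sigma$ has order $\delta$. The element
$\bw_1\sigma(\bw_1)\cdots\sigma^{\delta-1}(\bw_1)$ lies in $C(w)$. By
\eqref{eq:frob} and Lemma~\ref{lem:levi}, its operator is induced, up to a scalar,
by the inverse of $F^\delta$ on that factor. These operators are scalar on each
$R_L^E(u)$, and by (U2) they separate the members of $\mathcal U$. The algebra thus
contains the projections onto the $R_L^E(u)$. It suffices to find $|W(I)|$ operators
that are linearly independent on a given $R_L^E(u)$.

Let $x\in W(I)$ and put $w'=x^{-1}wx$. By (U3), $w'$ is also minimal for $u$. By (U1)
and (U4) there is $\beta\in\Br_I$ with $c_x=\mathbf x\beta\in C(w)$. By
\eqref{eq:comp}, $D_{c_x}$ is, up to a scalar, the operator
\[
 \Theta_{\Delta_x}(\phi)\colon H_c^*(X(w))\to H_c^*(X(w')),\qquad
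 \phi\colon\Delta_w\xrightarrow{\ \sim\ }\Delta_x*\Delta_{w'}*F\Delta_x^\vee,
\]
followed by an isomorphism induced from $L$. Each of the two varieties is a disjoint
union of pieces indexed by the rational parabolic subgroups $\bP$ of type $I$. The
piece for $\bP$ lies in the variety $\cB_\bP$ of Borel subgroups of $\bP$. So our
operator is a block matrix indexed by pairs $(\bP,\bP')$. It is a correspondence
supported on $\overline O_x$. Hence its block at a pair in relative position
$x'\in W(I)$ vanishes unless $x'\leq x$.

Consider a pair in position $x$. The intersection
$\overline O_x\cap(\cB_\bP\times\cB_{\bP'})$ lies in $O_x$. It is the graph of an
isomorphism $\cB_\bP\to\cB_{\bP'}$ that carries the piece of $X(w)$ onto the piece of
$X(w')$. Thus the block depends only on $\theta_{\Delta_x}(\phi)|_{O_x}$, and these
graphs define a nonzero element of $\Corr_{O_x}$. The only local system $m$ on $O_x$
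is the constant one. Since $\Delta_{w'}*F\Delta_x^\vee$ is invertible, $\phi$
identifies $Q_m$ with $\Hom^\bullet(\Delta_x,\nabla_x)\cong\sR$, and the image of
$\phi$ is a generator. This module is standard because $\Delta_w$ is extended by zero
from one orbit. By Lemma~\ref{lem:orbit}, $\Corr_{O_x}$ is a line, spanned by
$\theta_{\Delta_x}(\phi)|_{O_x}$. The block in position $x$ is therefore a nonzero
multiple of an isomorphism. By triangularity, the $D_{c_x}$ are linearly independent
on $R_L^E(u)$.
\end{proof}

For $\widehat\bE$ we have $\DL(K_w)=\bigoplus_{b\in A}b\,H_c^*(X(w))$. Let
$c\in C(w)\cap\Br a$. By the support of its correspondence, $D_c$ maps the summand
$b$ to the summand $ba$. Hence $R^E_{w,c}$ is supported on $Ea^{-1}$. There it is the
sum over $A$ of the conjugates of the function
\[
 r_{w,c}(h)=\str\bigl(hD_c\mid H_c^*(X(w))\bigr)\qquad(h\in Ea^{-1}).
\]
The space $H_c^*(X(w))^E$ has dimension one. Indeed, if $\bU$ is the unipotent radical
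of the Borel subgroup, the stack $[E\backslash X(w)]$ is the quotient of the affine
space $\bU\dot w\bU$ by an extension of a finite group by $\bU$. As $D_c$ is
invertible, it follows that
\begin{equation}\label{eq:trivial}
 \ip{R^E_{w,c}}{1_{\widehat E}}\ne0 .
\end{equation}

\begin{theorem}[Unipotent completeness]\label{thm:unip}
For $a\in A$, the functions $r_{w,c}$ with $c\in C(w)\cap\Br a$ span the unipotent
class functions on $Ea^{-1}$. Consequently the $R^E_{w,c}$ span the same space as
$\Uch(\widehat E)$.
\end{theorem}
\begin{proof}
For each $a$-stable $v\in\Uch(E)$ choose an extension $\tilde v$ to
$E\langle a\rangle$, and put $V_v(w)=\Hom_E(v,H_c^*(X(w)))$. The operator $a^{-1}D_c$
acts on $v\otimes V_v(w)$ as $\tilde v(a^{-1})\otimes d_v(c)$, with $d_v(c)$
invertible. The other isotypic components are moved, so
\[
 r_{w,c}=\sum_v\str\bigl(d_v(c)\bigr)\,\tilde v|_{Ea^{-1}}.
\]
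If the theorem fails, there are scalars $\lambda_v$, not all zero, such that
$\sum_v\lambda_v\str(d_v(c))=0$ for all $(w,c)$.

Among the $v$ with $\lambda_v\ne0$, choose $v_0$ whose pair $(I,u)$ has $|I|$ as small
as possible. Subject to this, require a minimal element $w$ for $u$ to be as short as
possible. Suppose that $\lambda_v\ne0$ and $V_v(w)\ne0$. Then $v$ occurs in
$R_{L_I}^E(u')$ for some constituent $u'$ of $H_c^*(X_{L_I}(w))$. The choice of $I$
forces $u'$ to be cuspidal. The choice of $w$ and \eqref{eq:minimal} then show that $w$
is minimal for $u'$. So $v$ occurs in the module $V$ of
Proposition~\ref{prop:generate}, as does $v_0$.

Since $a$ fixes $v_0$, it fixes $(I,u)$ by (U3). Hence $a(w)$ is minimal for $u$, and
(U1) and (U4) provide an element $c_0\in C(w)\cap\Br a$. Apply the relation to
$c=c_0c'$ for all $c'\in C(w)\cap\Br$. By Proposition~\ref{prop:generate},
\[
 \sum_v\lambda_v\str\bigl(f_v\,d_v(c_0)\bigr)=0
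\]
for arbitrary $f_v\in\End(V_v(w))$. Each $V_v(w)$ involved lies in a single degree.
Taking $f_{v_0}=d_{v_0}(c_0)^{-1}$ and the other $f_v$ zero gives $\lambda_{v_0}=0$, a
contradiction. The last assertion follows by averaging over $A$.
\end{proof}

\part{The Jordan decomposition}\label{part:JD}
\section{Comparison with the opposite form}\label{sec:compare}

Identify $X\otimes\mathbb Q$ with $Y\otimes\mathbb Q$ by a scalar product invariant
under $W$ and $\sigma$. By (H3), the categories $\cS^\circ$ for $\G$ and for
$\widehat\bE$ are then both identified with $\SBim$. In both cases $\Phi$ acts on the
degree-two part of $\sR$ by $q^{-1}\sigma$, and the functor
$B\mapsto B^a=\xi_a^{-1}*B*\xi_a$ acts by $a^{-1}$. Put $t(B)=\DL(B*\xi_z)$. For each
$a\in A$ fix an isomorphism $\Phi(\xi_a)\cong\xi_a$. It defines isomorphisms
\[
 U_a=\Theta_{\xi_a}\colon t(B)\to t(B^a),
\]
natural in $B\in\cD^\circ$. Finally put $B_0=\sR\otimes_{\sR^{W^\circ}}\sR$.

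\begin{lemma}[Rigidity]\label{lem:rigid}
Two graded monoidal autoequivalences of $\SBim$ with the same action on $\sR$ are
related by a unique monoidal isomorphism.
\end{lemma}
\begin{proof}
It suffices to compare the identity with a functor $\alpha$ that acts trivially on
$\sR$. Evaluation at $1\otimes1$ gives $\Hom^\bullet(B_0,B)=B$ for every $B$. Up to
shift, $B_0$ is the only indecomposable object whose endomorphism bimodule has the
graph of the longest element of $W^\circ$ in its support. The shift is detected by
$\Hom^\bullet(B_0,\sR)$. Hence there is a unique isomorphism $\alpha B_0\cong B_0$
compatible with the multiplication $B_0\to\sR$. It gives a natural isomorphism
\[
 B=\Hom^\bullet(B_0,B)\longrightarrow\Hom^\bullet(\alpha B_0,\alpha B)=\alpha B .
\]
The tensor product of two elements is computed through the unique degree-zero map
$B_0\to B_0\otimes_\sR B_0$ that is compatible with multiplication. This map is
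preserved by $\alpha$, so the isomorphism is monoidal. A natural automorphism of the
identity is determined by its scalar on $B_0$, and this scalar is $1$ if the
automorphism is monoidal.
\end{proof}

\begin{proposition}[The equivalence]\label{prop:equiv}
There is an equivalence $\cJ$ from the representations of $G$ with constituents in
$\E(G,s)$ to the unipotent representations of $\widehat E$, such that
$\cJ(\rho_{s,\cP})=1$. It matches the modules $t(B)$ for $B\in\SBim$, and the operators
$\Theta_M(\phi)$ for $M\in\SBim$. It matches each $U_a$ up to a scalar independent of $B$.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:hom} to $B*\xi_z$ and $B'*\xi_z$, for either group. Then
\[
 Q(M,M^\vee)=\Hom^\bullet(B*\Phi M,\,M*B').
\]
By (H2), only the objects $M=\xi_a*M_0$ with $a\in A$ and $M_0\in\cS^\circ$ contribute,
and no relation connects different $a$. Let $\cT^\circ(B,B')$ be the part with $a=1$.
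By Lemma~\ref{lem:rigid}, $\Phi$ is canonically the twist of bimodules by
$q^{-1}\sigma$. So $\cT^\circ$, with the composition \eqref{eq:comp}, is the same category
for both groups. Formula \eqref{eq:comp} also gives
\[
 \Hom(tB,tB')=\bigoplus_{a\in A}\cT^\circ(B^a,B')\,U_a,\qquad
 U_af=f^aU_a,\qquad U_{a'}U_a=\mu(a,a')U_{aa'},
\]
for $f$ in $\cT^\circ$. Here $f^a$ is formed with the isomorphism
$(\Phi M_0)^a\cong\Phi(M_0^a)$, and the last formula uses $(B^a)^{a'}\cong B^{aa'}$.
These isomorphisms are monoidal. By Lemma~\ref{lem:rigid} they are the evident
isomorphisms of twisted bimodules. The scalar $\mu(a,a')$ is the ratio of two
isomorphisms $\Phi(\xi_{aa'})\cong\xi_{aa'}$, so it does not depend on $B$. For both
groups, the modules $t(B)$ therefore form a crossed product of $\cT^\circ$ by the same
action of $A$. Only the cocycle $\mu$ can differ.

To compare the cocycles, take $B=B_0$. For $\bE$ this is the constant sheaf. By
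Theorem~\ref{thm:hom} for $\bE$, the algebra $\cT^\circ(B_0,B_0)$ is the full matrix
algebra on the cohomology of the flag variety, which has dimension $|W^\circ|$. Hence
$t(B_0)=V^{\oplus|W^\circ|}$, where $\End(V)$ is a twisted group algebra of $A$. Its
cocycle is $\mu\mu_0$, with $\mu_0$ depending only on the action of $A$. As $A$ is
abelian, all constituents of $V$ have the same multiplicity $e$, and $e=1$ exactly when
$\mu\mu_0$ is a coboundary.

For $\widehat E$ we have $V=\Ind_E^{\widehat E}1$, so $e=1$. For $G$, the Euler
characteristic of $t(B_0)$ is $\sum_wR_w$. By Corollary~\ref{cor:parity},
$|W^\circ|^{-1}\sum_wR_w$ is $e$ times a virtual character. Its scalar product with
$\Xi_\cP$ is $1$, so again $e=1$. The two cocycles $\mu$ are thus cohomologous. After
rescaling the $U_a$, the two crossed products coincide.

The Euler characteristics of the $t(B)$ span the same space as the $R_w$. By
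Corollary~\ref{cor:parity}, the constituents of the $t(B)$ form $\E(G,s)$, respectively
$\Uch(\widehat E)$. Passing to idempotent completions gives $\cJ$. The scalar product
just used shows that $\rho_{s,\cP}$ occurs in $V$. So $\cJ(\rho_{s,\cP})$ is a character
of $A$. Tensoring $\cJ$ with the inverse of this character only rescales the $U_a$.
\end{proof}

The objects $K_w$ and $\Delta(c)$ need not lie in $\cS$. To apply $\cJ$ we replace them
by complexes. For a word representing $\beta\in\Br$, let $\mathsf C(\beta)$ be the
corresponding product of the complexes $[B_r\to\one]$ and their duals. Rouquier proved
that it is invertible in the homotopy category of $\SBim$, and that up to homotopy
equivalence it depends only on $\beta$ \cite{Ro}. So the homotopy classes of degree-zero
maps between the complexes of two words for $\beta$ form a line.

Let $c=\beta a\in C(w)$. By \eqref{eq:comp}, $D_c$ is a multiple of the composite
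\[
 t(\Delta(\bw))\xrightarrow{\Theta_{\Delta(\beta)}}t\bigl(\Delta(a(\bw))\bigr)
 \xrightarrow{U_a}t\bigl(\Delta(a(\bw))^a\bigr)\cong t(\Delta(\bw)).
\]
Define an endomorphism $D'_c$ of the complex $t(\mathsf C(\bw))$ by the same formula.
Use the complexes $\mathsf C$ in place of the objects $\Delta$, and homotopy equivalences
in place of $\phi$ and $\ev$. Apply $\cyc$ termwise, with the Koszul sign.

\begin{lemma}[Passage to pure complexes]\label{lem:pure}
As functions of $g$, one has
$\str(gD_c\mid\DL K_w)\doteq\str(gD'_c\mid t(\mathsf C(\bw)))$. The second trace is
alternating for the total degree. For $c=1$ there is equality.
\end{lemma}
\begin{proof}
We use the filtered derived category \cite[3.1]{BBD}. Filter $\Delta(\mathbf r)$ so that
$\mathrm{gr}^0=B_r$ and $\mathrm{gr}^1=\one[-1]$, and give its inverse the dual
filtration. Each word then gives a filtered object with
$\mathrm{gr}^i\Delta(\beta)=\mathsf C(\beta)^i[-i]$. The connecting maps are the
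differentials of $\mathsf C(\beta)$. So $t(\mathsf C(\bw))$ is the $E_1$-page of a
spectral sequence converging to $\DL(K_w)$. The maps $\cyc$ and $U_a$ are filtered. The
last isomorphism in the composite above is induced by isomorphisms of the arrows
$B_r\to\one$, so it can be taken filtered too.

The remaining maps $\phi$ and $\ev$ are isomorphisms $K\to K'$ between the objects of two
words for one braid. By (H4) we may take them to be fixed by a power of Frobenius, the
terms of the complexes having weight zero. The obstruction to lifting such a map to a
filtered map lies in a space filtered by subquotients of the spaces
\[
 \Hom(\mathrm{gr}^iK,\mathrm{gr}^jK'),\qquad j<i .
\]
By (H4) these are pure of weight $i-j>0$. The obstruction is fixed by Frobenius, so it
vanishes. Each lift induces a chain map, which is homotopic to a scalar multiple of a
homotopy equivalence. Hence $D_c$ comes from a filtered map whose action on the
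$E_1$-page is homotopic to $\kappa D'_c$ for some scalar $\kappa$. If $\kappa$ were zero,
$D_c$ would be nilpotent on $\DL(K_w)\ne0$. But $D_c$ is invertible. Alternating traces
are the same on all pages, and the lemma follows.
\end{proof}

\begin{theorem}[Matching of the traces]\label{thm:match}
The traces can be scaled so that $\ip{R^G_{w,c}}{\Xi_\cP}=\ip{R^E_{w,c}}{1}=1$. With this
scaling and $\epsilon=\epsilon_\G\epsilon_{\bH^\circ}$,
\[
 \cJ(R^G_{w,c})=\epsilon R^E_{w,c},\qquad
 \rho(1)=|G|_{p'}|H|_{p'}^{-1}\,\cJ(\rho)(1)\quad(\rho\in\E(G,s)).
\]
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:equiv}, $\cJ$ matches the complexes $t(\mathsf C(\bw))$, and it
matches the operators $D'_c$ up to a scalar. Put $v=\cJ(\rho)$. Let $\eta_\rho=\pm1$
compare the parities of $\rho$ and $v$ given by Corollary~\ref{cor:parity}.
Lemma~\ref{lem:pure}, applied to both groups, gives
\[
 \ip{R^G_{w,c}}{\rho}=\kappa_{w,c}\,\eta_\rho\,\ip{R^E_{w,c}}{v},
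\]
where $\kappa_{w,c}\ne0$ is independent of $\rho$ and $\kappa_{w,1}=1$. The expansion of
the regular character in Deligne--Lusztig characters \cite[7.5]{DL} gives
\[
 \rho(1)=\frac{\epsilon_\G|G|_{p'}}{|A|\,|W^\circ|}\sum_w\frac{\epsilon_{\bT_w}}{|T_w|}\ip{R^G_{w,1}}{\rho},
 \qquad
 v(1)=\frac{\epsilon_{\bH^\circ}|H^\circ|_{p'}}{|W^\circ|}\sum_w\frac{\epsilon_{\bT_w}}{|T_w|}\ip{R^E_{w,1}}{v}.
\]
Both degrees are positive. Hence $\eta_\rho=\epsilon$, and the degree formula holds.
Since $\cJ(\rho_{s,\cP})=1$, we obtain $\ip{R_w}{\rho_{s,\cP}}=\epsilon$, and so
$\ip{\rho_{s,\cP}}{\Xi_\cP}=\epsilon$. Therefore
$\ip{R^G_{w,c}}{\Xi_\cP}=\kappa_{w,c}\ip{R^E_{w,c}}{1}$. This is nonzero by
\eqref{eq:trivial}, and after the scaling $\kappa_{w,c}=1$.
\end{proof}

\section{From the opposite form to the centralizer}\label{sec:dual}

By \eqref{eq:adjoint} we may take $\bE$ adjoint here, so that $H=H^\circ\rtimes A$. No
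single diagram automorphism need be suitable for all cosets at once. We therefore work
one coset at a time.

Let an abelian group $\Gamma$ act on the Dynkin diagram. An \emph{inversion} for $\Gamma$
is a diagram automorphism that inverts the action of $\Gamma$ by conjugation and
stabilizes each $\Gamma$-orbit of nodes. Inversions exist. To construct one, choose a
component $D$ in each orbit of components. Its stabilizer acts on it through a cyclic
group of order at most three. Let $\iota_0$ be a transposition of $D=D_4$ if this order
is three, and the identity of $D$ otherwise. Then $\gamma x\mapsto\gamma^{-1}\iota_0(x)$,
for $x\in D$ and $\gamma\in\Gamma$, defines an inversion.

For $a\in A$ choose an inversion $\iota_a$ for $\langle\sigma,a\rangle$. As a pinned
automorphism of $\bE$ it carries $E$ onto $H^\circ$. For a unipotent class function $f$
on $Ea^{-1}$, define a function on $H^\circ a$ by
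\[
 \iota(f)\bigl(\iota_a(h)a\bigr)=f(ha^{-1})\qquad(h\in E).
\]

\begin{proposition}[The canonical relabelling]\label{prop:iota}
The map $\iota$ is independent of the inversions. It induces a degree-preserving bijection
$\Uch(\widehat E)\to\Uch(H)$ that fixes the trivial character. It commutes with
Harish--Chandra induction from the subgroups $L_I\rtimes A'$. It takes $R^E_{w,1}$ to
$\Ind_{H^\circ}^HR^{\bH^\circ}_{\bT_w^*}(1)$, where $\bT_w^*\subset\bH^\circ$ is the torus
dual to $\bT_w$.
\end{proposition}
\begin{proof}
We use the following results of Lusztig and Malle \cite[Theorems~2.4 and~2.5]{Ma}. A
unipotent character of a simple adjoint group extends to its stabilizer in the group of
diagram and field automorphisms. It is fixed by all of these, with two exceptions. In
split type $D_{2m}$, the graph involution exchanges the two characters of a degenerate
symbol. In split type $D_4$, two triples of characters are permuted in the same way as the
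three end nodes. (For the few small groups that are not almost simple, the automorphisms
concerned form a cyclic group of field automorphisms.) Passing to wreath products, each
$u\in\Uch(E)$ extends to its stabilizer in the group of diagram automorphisms that commute
with $\sigma$.

Let $\Gamma\supset\langle\sigma,a\rangle$ be abelian and fix $u$. Let $\kappa$ be a diagram
automorphism that commutes with $\sigma$ and $a$ and stabilizes each $\Gamma$-orbit of
nodes. We claim that
\begin{equation}\label{eq:fix}
 \kappa\text{ fixes every extension of $u$ to }E\langle a\rangle .
\end{equation}
On a component $D$, the map $\kappa$ differs from an element of $\Gamma$ by an automorphism
of $D$ that preserves the orbits of the stabilizer of $D$ in $\Gamma$. By the list above,
this automorphism fixes the corresponding factor of $u$. So $\kappa$ fixes $u$. Then $u$
extends to $E\langle a,\kappa\rangle$, and \eqref{eq:fix} follows because $\kappa$ commutes
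with $a$.

Apply \eqref{eq:fix} to the ratio of two inversions. It shows that $\iota$ is independent
of the choices, and hence that it commutes with conjugation by $A$. Let $A_u$ be the
stabilizer of $u$, and let $\tilde u$ be an extension to $EA_u$. Again by \eqref{eq:fix},
$\iota(\tilde u)$ can be computed on all cosets with one inversion for
$\langle\sigma\rangle A_u$. It is therefore an irreducible character of $H^\circ A_u$
extending $\iota(u)$, and $\iota(u)$ has stabilizer $A_u$. Clifford induction gives the
bijection. An inversion for $\langle\sigma,a\rangle$ restricts to an inversion on each
stable subdiagram $I$. This proves the compatibility with Harish--Chandra induction, coset
by coset.

The torus $\bT_w^*$ has type $(w\sigma)^{-1}$. We must show that
$\iota_1w\sigma\iota_1^{-1}$ is conjugate to this element under $W^\circ$. Take the
inversion constructed above and pass to the return map on $D$. The assertion becomes that
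$\iota_0x\iota_0^{-1}$ and $x^{-1}$ are conjugate under $W_D$, for $x\in W_D\tau$. Here
$\tau$ is the automorphism of $D$ induced by the return map of $\sigma$. The group
$W_D\langle\tau,\iota_0\rangle$ is a Weyl group: it is $W_D$, $W_D\times\{\pm1\}$, $W(B_m)$
or $W(F_4)$. So $x$ is conjugate to $x^{-1}$ in this group. Multiplying the conjugating
element by a power of $x$ puts it in $W_D\iota_0$.
\end{proof}

We put $R^H_{w,c}=\iota(R^E_{w,c})$. For $c=\beta a$ this function is supported on the
coset $H^\circ a$. By transport of structure, it is the braid trace of $H$ itself for the
pair $(\iota_a(w),\iota_a(\beta)a^{-1})$, scaled so that $\ip{R^H_{w,c}}{1_H}=1$.

\section{The unique Jordan decomposition}\label{sec:end}

\begin{lemma}[Central modifications]\label{lem:central}
For $\zeta\in Z(\G^*)^{F^*}$, with linear character $\hat\zeta$, the traces for $s\zeta$ are
the functions $R^G_{w,c}\hat\zeta$. If $f\colon\G\to\G'$ is a regular embedding or a quotient
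by a central torus, and $s=f^*(s')$, then $R^{G'}_{w,c}\circ f=R^G_{w,c}$ for each pair
$(w,c)$ attached to $s'$.
\end{lemma}
\begin{proof}
The Kummer system of $\zeta$ extends to an $F$-stable multiplicative local system on $\G$
\cite[\S2]{LY}. Its pull-back under the Lang map is constant, with $G$ acting by
$\hat\zeta$. Tensoring with it is a monoidal functor that commutes with $F$ and $\cyc$, and
it twists $\DL$ by $\hat\zeta$. Likewise $f$ identifies the flag varieties. So pull-back by
$f$ is monoidal on the summands concerned and commutes with $\DL$ and $\cyc$. This gives both
statements up to scalars. The scalars are $1$ because $\Xi_\cP\hat\zeta=\Xi_\cP$, and because
the adjoint of pull-back by $f$ sends $\Xi_\cP$ to $\Xi_{f(\cP)}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:complete} and~\ref{thm:main}]
Put $J=\iota\circ\cJ$. By Theorem~\ref{thm:match} and Proposition~\ref{prop:iota}, this is a
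bijection $\E(G,s)\to\Uch(H)$ whose linear extension satisfies
\begin{equation}\label{eq:linear}
 J(R^G_{w,c})=\epsilon_\G\epsilon_{\bH^\circ}R^H_{w,c}.
\end{equation}
For a bijection, \eqref{eq:linear} is equivalent to \eqref{eq:main}. By
Theorem~\ref{thm:unip}, the right-hand sides span the same space as $\Uch(H)$. This proves
Theorem~\ref{thm:complete}. It also shows that $J$ is the only linear map satisfying
\eqref{eq:linear}, which gives uniqueness. Assertion (1) has been proved along the way. By
Theorem~\ref{thm:complete}, each linear identity below need only be checked on the traces.

\smallskip\noindent\emph{Harish--Chandra induction.}
Choose $\bT^*\subset\bL^*$ and $\bB^*\subset\bP^*$. Then $\bL$ and $\G$ have the same pair
$(\cL,z)$ and the same sign $\epsilon$. The opposite form for $\bL$ is a subgroup
$\bL_I\rtimes A'$ of $\widehat\bE$. Lemma~\ref{lem:levi} with $\nu=1$ and
Proposition~\ref{prop:iota} give
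\[
 R_L^G(R^L_{w,c})\doteq R^G_{w,c},\qquad R_{H_L}^H(R^{H_L}_{w,c})\doteq R^H_{w,c}.
\]
Harish--Chandra restriction sends $\Xi_\cP$ to $\Xi_{\cP_L}$ and $1_H$ to $1_{H_L}$. So both
relations are equalities, and (2) follows.

\smallskip\noindent\emph{Bijective morphisms.}
Such an $f$ is a universal homeomorphism. It therefore carries the normalized traces of $G$ to
those of $G'$, along the induced isomorphism of the data $(W^\circ,S,A,\sigma)$. The dual $f^*$
restricts to a bijective morphism $\bH'\to\bH$ that induces the inverse isomorphism of these
data. It carries the traces of $H'$ to those of $H$, and inversions to inversions. This
proves (3).

\smallskip\noindent\emph{Regular embeddings and change of pinning.}
For $\widetilde\G$ the group $A$ is trivial. For $c\in\Br$, the function $R^H_{w,c}$ is induced
from the corresponding trace of $H^\circ$. So Lemma~\ref{lem:central} gives the first formula
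of (4).

Now let $c\in C(w)\cap\Br a$, and put $\zeta=a(\tilde s)\tilde s^{-1}$. Extend $K_w$ and
$\Delta(c)$ to $\widetilde\G$, with left monodromy $\tilde s$. The right monodromy of the extended
$\Delta(c)$ is $a^{-1}(\tilde s)=\tilde s\zeta^{-1}$. The construction of $D_c$ then gives an
isomorphism of $\widetilde G$-modules $V\to V\otimes\hat\zeta^{-1}$, where $V$ restricts to
$\DL(K_w)$. Thus $gD_cg^{-1}=\chi_g(a)D_c$, and
\[
 R^G_{w,c}\circ\Ad(g)^{-1}=\chi_g(a)R^G_{w,c}.
\]
The left side is the trace normalized by the pinning $\Ad(g)\cP$. Since $R^H_{w,c}$ is supported
on $H^\circ a$, the second formula of (4) follows from \eqref{eq:linear}.

\smallskip\noindent\emph{Connected centre.}
By \cite[Theorem~7.1]{DM90}, there is only one family of bijections for groups with connected
centre that has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item It satisfies the scalar-product formula.
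\item For $s=1$ it preserves Frobenius eigenvalues. On the principal series it also preserves
the corresponding characters of the Iwahori--Hecke algebra.
\item It is unchanged when $s$ is multiplied by a central element $\zeta$ and $\rho$ by $\hat\zeta$.
\item It commutes with signed Lusztig induction from a Levi $\bL$ with $\bH\subset\bL^*$.
\item For $\G$ of type $E_8$ and $\bH$ of type $E_7A_1$ or $E_6A_2$, it commutes with induction of
the cuspidal part of the series from a Levi $\bL$ of type $E_7$ or $E_6$ with $\bL^*\subset\bH$.
\item It commutes with inflation from the quotient by a central torus.
\item It is compatible with direct products.
\end{enumerate}
For $J$, property (i) is part of (1). Properties (iii) and (vi) follow from
Lemma~\ref{lem:central}, and (vii) follows from the K\"unneth formula.

For (ii), let $\delta$ be the order of $\sigma$ on $S$ and take
$c=\bw\sigma(\bw)\cdots\sigma^{\delta-1}(\bw)$. By \eqref{eq:frob}, the normalized operator for
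$c^k$ is $(q^{-\delta l(w)}F^\delta)^{-k}$ on both sides. Choose $w$ with $\ip{R_w}{\rho}\ne0$. Then
\eqref{eq:main} for all $k$ shows that $\rho$ and $J(\rho)$ share an eigenvalue of $F^\delta$.

Next take $w=1$, and let $r$ be a Coxeter generator of $W^F$. By the proof of
Proposition~\ref{prop:generate}, $1$ and $D_{\mathbf r}$ span the rank-one subalgebra of the Hecke
algebra attached to $r$. The functor $\cJ$ matches these subalgebras, by the proof of
Lemma~\ref{lem:pure}, and it matches the trivial representations. So it matches the unique
nontrivial idempotents in these subalgebras that fix the constant functions. The parameters on the
two sides are equal, so $\cJ$ matches the standard generators. An inversion for $\sigma$ fixes these
generators. This proves (ii).

For (iv) and (v) we use Lemma~\ref{lem:levi} with arbitrary $\nu$, for $\G$ and for $\bE$. When the
centre is connected, $\Xi_\cP$ is uniform \cite[10.7]{DL}. Its Lusztig restriction to $L$ is again
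uniform and has scalar product $1$ with every Deligne--Lusztig character. It is therefore the
function $\Xi$ of $L$. The trivial character of $E$ restricts to the trivial character. Hence both
relations given by Lemma~\ref{lem:levi} are equalities, and $\cJ$ commutes with Lusztig induction,
with the signs imposed by (i). In (iv) and (v), the diagram of $\bH_L$ is a union of components of
that of $\bH$. Induction in $\bE$ is then the identity on these components and Deligne--Lusztig
induction from a torus on the others. It commutes with $\iota$ by Proposition~\ref{prop:iota}. This
proves (iv) and (v), and hence (5).
\end{proof}

\end{document}
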